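\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled]{algorithm2e}
\SetAlgorithmName{Mechanism}{Mechanism}{List of Mechanisms}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}

\title{Impartial Selection with Logarithmic Loss}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In impartial selection, $n$ agents vote on one another and a mechanism picks a winner, in such a way that no agent's ballot affects its own chance of winning. The loss of the mechanism is the expected difference between the highest score and the winner's score. For approval ballots, the best previous guarantee we know of is $O(n^{2/3}\log^{1/3}n)$, and constant loss had not been ruled out.

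We show that the optimal loss grows polylogarithmically:
\begin{itemize}
\item Constant loss is impossible. Every randomized impartial mechanism loses at least $(\log n)^{2/3-o(1)}$ with approval ballots, and $\Omega(\log n/\log\log n)$ when votes take values in $[0,1]$.
\item Loss $O(\log n)$ is achievable in both models, by a mechanism that always names a winner and is impartial for every outcome of its random choices. The mechanism discounts each ballot according to how close its author is to winning, and solves for the scores as a fixed point.
\end{itemize}
\end{abstract}

\section{Introduction}

Voting theory usually treats the voters and the candidates as different people. Often they are the same. A committee elects its chair, a society awards a prize to a member, and applicants for a grant review one another's proposals. An agent who wants to win then has a reason to withhold support from its rivals, and the votes stop measuring merit.

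Impartial selection, introduced by Alon, Fischer, Procaccia and Tennenholtz \cite{AFPT11} and by Holzman and Moulin \cite{HM13}, removes this incentive. Each of $n$ agents submits a ballot on the others, and an agent's \emph{score} is the sum of the votes it receives. A mechanism is \emph{impartial} if the probability that it selects an agent does not depend on that agent's ballot. Subject to this constraint, it should select an agent with a high score.

We ask how many votes impartiality costs. Caragiannis, Christodoulou and Protopapas \cite{CCP22} proposed this additive measure. They gave randomized mechanisms that lose $O(\sqrt n)$ votes when each agent nominates one other, and $O(n^{2/3}\log^{1/3}n)$ votes when agents may approve any number of others. Their work left open whether a polynomial loss is necessary and, at the other extreme, whether a constant loss is achievable. We show that the answer to both questions is no.

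We work in two models. In the \emph{approval} model each vote is $0$ or $1$. In the \emph{weighted} model, which describes peer grading and peer review, each vote is a number in $[0,1]$.

\subsection{Our results}

\subsubsection{No impartial mechanism has constant loss}

One ballot changes each score by at most $1$, so it is natural to hope that hiding the winner's ballot costs only a few votes. This hope fails for all randomized mechanisms, including those that may select nobody.

\begin{theorem}[informal restatement of Theorem \ref{thm:approval}]
In the approval model, every impartial mechanism has loss at least $(\log n)^{2/3-o(1)}$.
\end{theorem}

Weighted votes allow a simpler construction and a larger bound.

\begin{theorem}[restatement of Theorem \ref{thm:weighted}]
In the weighted model, every impartial mechanism has loss $\Omega(\log n/\log\log n)$.
\end{theorem}

Both bounds come from an ambiguity. The mechanism must judge an agent without reading its ballot. If the agent appears to lead, it may really be ahead, or it may be one of many tied agents who each appear to lead once their own votes for the others are removed. In the second case it can receive only a small probability. We build random profiles in which this ambiguity affects every agent near the top at once.

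\subsubsection{A mechanism with logarithmic loss}

\begin{theorem}[restatement of Theorem \ref{thm:upper}]
In the weighted model, and hence in the approval model, there is a mechanism with loss $O(\log n)$. It always selects an agent, and it is a distribution over deterministic impartial mechanisms.
\end{theorem}

The optimal loss is therefore determined up to a factor $O(\log\log n)$ in the weighted model, and it is $(\log n)^{\Theta(1)}$ in the approval model. The upper bound also applies to single nominations, where it replaces $O(\sqrt n)$.

As an example, suppose that two agents are nearly tied and far ahead of the rest. We can discard their two ballots and compare them using the others. In general one would like to discard the ballots of all contenders. But the list of contenders depends on the ballots. A leader can push a third agent onto the list, which removes that agent's votes and may change the winner.

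Our solution resembles a feedback rule of Braverman, Mao, Schneider and Weinberg \cite{BMSW17}. They study bandit arms that collude against a learner. In their equilibrium, arm $i$ passes on the amount $\theta(1-p_i)$, where $p_i$ is its current probability of being chosen and $\theta$ is small. What an arm passes on thus shrinks as its standing rises, and vanishes when it is sure to be chosen.

In our mechanism, a similar rule is in the hands of the designer. Agent $i$ passes on a $1-p_i$ fraction of its ballot, where $p_i\in[0,1]$ now measures how close $i$ is to winning according to the \emph{discounted} scores. There is only one round, so the feedback loop becomes a fixed-point equation. When the feedback is weak, the equation has exactly one solution. An agent with $p_i=1$ contributes nothing to that solution and cannot change it, so any such agent may be selected. Random perturbations make it likely that one of these agents has a high score.

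\subsection{Related work}

Early work measured the ratio between the winner's expected score and the highest score. In the approval model the best ratio is $1/2$ \cite{AFPT11,FK15}. Bousquet, Norin and Vetta \cite{BNV14} showed that the ratio can approach $1$ as the highest score grows. Weighted votes are studied in \cite{KLMP15,CGS23}.

The closest work to ours is \cite{CCP22}. Besides the two guarantees above, it proves an $\Omega(\sqrt n)$ lower bound for a restricted class called strong sample mechanisms. We know of no earlier superconstant lower bound for unrestricted randomized mechanisms. The same authors obtained loss $O(\log^2 n)$ when approvals are drawn independently according to known popularities \cite{CCP23}. Our guarantee needs no prior.

Cembrano, Fischer, Hannon and Klimm \cite{CFHK24} proved that deterministic impartial mechanisms lose $n-1$ in the approval model, so randomness is essential. They also gave a deterministic mechanism with loss $O(\sqrt n)$ for single nominations. It repeatedly deletes the ballots of high-scoring agents, and our discounts can be viewed as a continuous form of such deletion.

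Our discounts also resemble the feedback rule of \cite{BMSW17}. Several tools are borrowed. Selecting a leader after adding exponential noise is familiar from online learning \cite{KV05}, and noisy selection gives approximate incentive guarantees in differential privacy \cite{MT07}. Lemma \ref{lem:spacing} is essentially due to Miller, Peng, Vladu and Xu \cite{MPVX15}. The lower bounds use the Shtarkov sum \cite{Sht87}, Behrend's choice of a sphere in a grid \cite{Beh46}, and the square-root composition of Laplace noise \cite{DRV10}. Their counting argument resembles hat-guessing strategies that concentrate many wrong guesses on a few configurations \cite{EMV03}.

\subsection{Open Problems and Future Directions}

Our bounds do not match exactly. A factor of $\log\log n$ remains in the weighted model. In the approval model we locate the exponent of $\log n$ only between $2/3$ and $1$. Are approval ballots easier than weighted ones?

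Our lower bounds use ballots that support many agents. They say nothing about single nominations, where constant loss may still be possible.

Our upper bound depends on the number of agents even when all scores are small. Can $\log n$ be replaced by the logarithm of the highest score?

\section{Preliminaries}

\subsection{Profiles and Scores}

There are $n\ge2$ agents, and $[n]=\{1,\dots,n\}$. A \emph{profile} is an $n\times n$ matrix $A$ with zero diagonal. The entry $A_{ij}$ is the vote of $i$ for $j$, and row $i$ is the \emph{ballot} of $i$. The two models differ in the entries they allow.
\begin{enumerate}
\item \textbf{Approval:} every entry lies in $\{0,1\}$.
\item \textbf{Weighted:} every entry lies in $[0,1]$.
\end{enumerate}
The score of $j$ is $d_j(A)=\sum_iA_{ij}$, and $\Delta(A)=\max_jd_j(A)$.

\subsection{Impartial Mechanisms}

A mechanism $M$ assigns selection probabilities $M_1(A),\dots,M_n(A)\ge0$, with sum at most $1$, to each profile. With the remaining probability it selects nobody.

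\begin{definition}[Impartiality]
$M$ is \emph{impartial} if $M_i(A)=M_i(A')$ whenever $A$ and $A'$ differ only in row $i$. It is \emph{universally impartial} if it is a distribution over deterministic impartial mechanisms.
\end{definition}

\begin{definition}[Loss]
The \emph{loss} of $M$ is
\[
\sup_A\Big(\Delta(A)-\sum_iM_i(A)\,d_i(A)\Big).
\]
\end{definition}

For finitely supported distributions $\mu$ and $\pi$ on a vector space, $\mu*\pi$ denotes the law of the sum of independent samples from $\mu$ and $\pi$.

\section{Negative Results}

This section proves lower bounds for arbitrary impartial mechanisms. We first reduce the task to building a gadget that forces a small loss, and show that the losses from many copies add up. We then build a gadget for each model.

\subsection{From Gadgets to Lower Bounds}

It is convenient to describe a ballot by what it withholds. An agent with \emph{veto} vector $b$ casts the votes $1-b$. If the scores are $x$, then without this agent's ballot they are $x+b$, up to a common shift.

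\begin{definition}[Gadget]
A \emph{gadget} consists of a finite set $W$ with $|W|\ge2$, a positive integer $L$, and the following finitely supported distributions:
\begin{enumerate}
\item a veto distribution $\pi_w$ on $[0,1]^W$ for each $w\in W$;
\item two score distributions $\mu$ and $\kappa$ on $[-L,L]^W$.
\end{enumerate}
It is \emph{integral} if all these distributions are supported on integer vectors. Its \emph{leakage} is
\[
\Lambda=\sum_y\max_{w\in W}(\mu*\pi_w)(y).
\]
\end{definition}

One should think of $\mu$ as typical scores and of $\kappa$ as a large tie. The leakage measures how much a veto reveals about its author when it is added to typical scores.

\begin{definition}[Margin and Ratio]
Fix $R>0$ and $\theta\in(0,1]$. An element $w\in W$ is a \emph{suspect} at $x$ if
\[
(\kappa*\pi_w)(x)\ge R\Lambda\,\mu(x).
\]
A vector $x$ is \emph{good} if every $w$ with $x(w)>\max x-\theta$ is a suspect at $x$. The gadget has \emph{margin} $\theta$ and \emph{ratio} $R$ if $x\sim\mu$ is good with probability at least $1/2$.
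\end{definition}

Informally, $w$ is a suspect when $x$ is well explained by a tie together with a veto of $w$. A gadget with ratio $R$ also has every smaller ratio.

\begin{lemma}\label{lem:product}
Let $r$ be a positive integer, and suppose there is a gadget with margin $\theta$ and ratio $4r$. If $n\ge2|W|^r+2r(L+1)$, then every impartial mechanism in the weighted model has loss at least $\theta r/4-2$. If the gadget is integral, the same holds in the approval model.
\end{lemma}

\begin{proof}
Identify $N=|W|^r$ of the agents with the tuples $u=(u_1,\dots,u_r)\in W^r$. We call them \emph{candidates}, and we call the other agents \emph{dummies}. Dummies receive no votes.

A \emph{state} is a tuple $x=(x_1,\dots,x_r)$ of vectors in $\R^W$, and we write $x(u)=\sum_cx_c(u_c)$. A state is \emph{admissible} if its entries lie in $[-L-1,L+1]$ and, in the integral case, are integers. For $b\in\R^W$, let $b^{(c)}$ be the state with $b$ in position $c$ and zero elsewhere.

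\medskip\noindent\emph{The profile of a state.}
Given an admissible $x$, generate a profile as follows. Independently, each candidate $u$ draws a uniform position $c_u\in[r]$ and a veto $b\sim\pi_{u_{c_u}}$, and sets $\beta_u=b^{(c_u)}$. It gives the vote $1-\beta_u(u')$ to each other candidate $u'$. The dummies together give $u'$ the amount
\[
z(u')=r(L+1)+x(u')+\sum_{u\in W^r}\beta_u(u'),
\]
with the $t$th dummy contributing $\min\{1,\max\{0,z(u')-t+1\}\}$. There are enough dummies, since $0\le z(u')\le N+2r(L+1)\le n-N$. If the gadget is integral, all votes are $0$ or $1$. The score of $u'$ is
\begin{equation}\label{eq:score}
d_{u'}=N-1+r(L+1)+x(u')+\beta_{u'}(u'),
\end{equation}
where the last term lies in $[0,1]$. In particular $\Delta\ge N-1\ge r$.

\medskip\noindent\emph{The constraint from impartiality.}
All rows other than row $u$ are determined by the state $y=x+\beta_u$ and the vetoes $(\beta_{u'})_{u'\ne u}$. These vetoes are independent of $\beta_u$, and their law does not depend on $x$. By impartiality, the probability that $u$ wins given $x$ and $\beta_u$ is therefore a function $\rho_u(y)\ge0$ of $y$ alone. Set $\rho_u(y)=0$ for states $y$ that never arise in this way.

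The winning probabilities sum to at most $1$, and each candidate draws a given position with probability $1/r$. Hence, for every admissible $x$ and every $c\in[r]$,
\begin{equation}\label{eq:feasible}
\sum_u\E_{b\sim\pi_{u_c}}\big[\rho_u(x+b^{(c)})\big]\le r.
\end{equation}

\medskip\noindent\emph{Suspects rarely win.}
Now draw $x_1,\dots,x_r$ independently from $\mu$, generate the profile, and run the mechanism. For $c\ne c'$, let $P_{c,c'}$ be the probability that the winner is a candidate $u$ such that $c_u=c$ and $u_{c'}$ is a suspect at $x_{c'}$. Then
\[
P_{c,c'}=\frac1r\sum_u\sum_y\rho_u(y)\,(\mu*\pi_{u_c})(y_c)\,
\one[u_{c'}\text{ is a suspect at }y_{c'}]\prod_{e\ne c}\mu(y_e).
\]
Let $\bar\mu=\Lambda^{-1}\max_w(\mu*\pi_w)$, which is a probability distribution. The definitions give
\[
(\mu*\pi_{u_c})(y_c)\le\Lambda\bar\mu(y_c),\qquad
\one[u_{c'}\text{ is a suspect at }y_{c'}]\,\mu(y_{c'})\le\frac{(\kappa*\pi_{u_{c'}})(y_{c'})}{4r\Lambda}.
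\]
Let $x'$ be a random state with independent positions, where $x'_c\sim\bar\mu$, $x'_{c'}\sim\kappa$, and all other positions have law $\mu$. This state is admissible, and its law does not depend on $u$. Substituting the two bounds and applying \eqref{eq:feasible} to $x'$ and $c'$, we get
\[
P_{c,c'}\le\frac1{4r^2}\,\E_{x'}\sum_u\E_{b\sim\pi_{u_{c'}}}\big[\rho_u(x'+b^{(c')})\big]\le\frac1{4r}.
\]

If a candidate $u$ wins, let $S$ be the number of positions $c'$ at which $u_{c'}$ is a suspect at $x_{c'}$. Otherwise let $S=0$. Counting the position $c_u$ separately,
\[
\E[S]\le1+\sum_{c\ne c'}P_{c,c'}\le1+\frac r4.
\]

\medskip\noindent\emph{The loss.}
Let $G$ be the number of positions $c$ for which $x_c$ is good, so $\E[G]\ge r/2$. If a candidate $u$ wins, then by \eqref{eq:score},
\[
\Delta-d_u\ge\sum_c\big(\max x_c-x_c(u_c)\big)-1\ge\theta(G-S)-1.
\]
If no candidate wins, the mechanism loses $\Delta\ge r$, and the same bound holds. The expected loss on our random profile is thus at least $\theta(r/4-1)-1\ge\theta r/4-2$. Some fixed profile does at least as badly.
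\end{proof}

\subsection{Weighted Model}

We need one veto to point to its author, while the sum of two vetoes reveals much less about either author. Vetoes that depend affinely on a point of the hypercube have this property, because many pairs of points have the same sum.

\begin{theorem}\label{thm:weighted}
In the weighted model, every impartial mechanism has loss $\Omega(\log n/\log\log n)$.
\end{theorem}

\begin{proof}
Let $W=\{0,1\}^D$, and let $\operatorname{dist}$ be Hamming distance. For $g\in W$ define $a_g\in[0,1]^W$ by
\[
a_g(w)=1-\frac{\operatorname{dist}(g,w)}D=\frac1D\sum_{t=1}^D(1-g_t-w_t+2g_tw_t).
\]
These $2^D$ vectors are distinct. Let $\mu$ be uniform on them, let $\kappa$ be the point mass at zero, and let $\pi_w$ be uniform on $\{a_g:\operatorname{dist}(g,w)\le D/20\}$. Take $L=1$.

The vector $a_g+a_{g'}$ depends only on $g+g'\in\{0,1,2\}^D$. So the distributions $\m\mu*\pi_w$ are all supported on one set of at most $3^D$ points. Each gives mass at most $2^{-D}$ to any point, because $\mu$ does. Therefore $\Lambda\le(3/2)^D$.

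A Hamming ball of radius $D/20$ has at most $2^{H(1/20)D}$ points, where $H$ is the binary entropy and $H(1/20)<0.29$. If $a_g(w)>1-1/20$, it follows that
\[
\frac{(\kappa*\pi_w)(a_g)}{\Lambda\,\mu(a_g)}\ge(4/3)^D\,2^{-0.29D}\ge2^{D/8}.
\]
The gadget thus has margin $1/20$ and ratio $2^{D/8}$.

Take $D=\lceil8\log_2(4r)\rceil$. Lemma \ref{lem:product} gives loss at least $r/80-2$ whenever $n\ge2^{Dr+1}+4r$. This allows $r=\Omega(\log n/\log\log n)$.
\end{proof}

\subsection{Approval Model}

The gadget above uses fractional votes. To imitate them with approvals, we replace each element by a large pool, and we encode a fractional score by the number of pool members who escape all vetoes.

\begin{lemma}\label{lem:gadget}
For every sufficiently large integer $D$, there is an integral gadget with margin $1$ and ratio $4\cdot2^{D^2-6D}$ such that $L\le|W|$ and $\log_2|W|\le2^{D^2/2+5D}$.
\end{lemma}

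\begin{proof}[Proof Sketch]
The pools are indexed by a set $V$ of integer points on a sphere. A veto from pool $v$ spares each member of pool $\lambda$ with probability $Q^{-\|v-\lambda\|^2/2}$, for a large $Q$. Under $\kappa$, each pool has two untouched members in expectation. After a veto from $v$, the untouched members typically all lie in pool $v$, which identifies that pool.

After vetoes from $v$ and $v'$, the total thinning of each pool depends only on $v+v'$. The way this total splits between the two vetoes is hidden by including in $\kappa$ random numbers of decoy vetoes of each strength. Appendix \ref{app} gives the complete argument.
\end{proof}

\begin{theorem}\label{thm:approval}
In the approval model, for all sufficiently large $n$, every impartial mechanism has loss at least $(\log n)^{2/3}\,2^{-O(\sqrt{\log\log n})}$.
\end{theorem}

\begin{proof}
Let $D$ be the largest integer with $2^{3D^2/2}\le\log_2n$, and let $r=2^{D^2-6D}$. The gadget of Lemma \ref{lem:gadget} satisfies
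\[
\log_2\big(2|W|^r+2r(L+1)\big)\le2+r\log_2|W|\le2+2^{3D^2/2-D}\le\log_2n.
\]
By Lemma \ref{lem:product}, the loss is at least $r/4-2$. Finally,
\[
r=2^{(D+1)^2-8D-1}\ge(\log_2n)^{2/3}\,2^{-8D-1},
\]
and $D=O(\sqrt{\log\log n})$.
\end{proof}

\section{Positive Results}

We now construct a mechanism with logarithmic loss in the weighted model. We first show that any sufficiently slowly varying discount yields an impartial mechanism. We then choose a random discount that gives small loss.

\subsection{Discounted Scores and Impartiality}

\begin{definition}[Discount Rule]
A \emph{discount rule} is a map $p:\R^n\to[0,1]^n$ such that, for all $s,s'\in\R^n$,
\[
p_1(s)=1\qquad\text{and}\qquad\|p(s)-p(s')\|_1\le\tfrac12\|s-s'\|_\infty.
\]
\end{definition}

The first condition makes agent $1$ a default, so that some agent is always eligible to win. Given a profile $A$ and a discount rule $p$, the \emph{discounted scores} are defined by the equations
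\begin{equation}\label{eq:fixed}
s_j=\sum_{i=1}^n\big(1-p_i(s)\big)A_{ij},\qquad j\in[n].
\end{equation}

\begin{lemma}\label{lem:fixed}
Let $p$ be a discount rule.
\begin{enumerate}
\item For every $A$, the system \eqref{eq:fixed} has a unique solution $s^*$.
\item If $p_i(s^*)=1$, then changing the ballot of $i$ does not change $s^*$.
\item Let $p'$ be a discount rule with $\|p(s)-p'(s)\|_1\le k$ for all $s$, and let $s'$ be its solution for the same profile. Then $\|s^*-s'\|_\infty\le2k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F(s)$ be the vector of right-hand sides in \eqref{eq:fixed}. Since $0\le A_{ij}\le1$,
\[
\|F(s)-F(\tilde s)\|_\infty\le\|p(s)-p(\tilde s)\|_1\le\tfrac12\|s-\tilde s\|_\infty.
\]
The first claim follows from the contraction mapping theorem.

If $p_i(s^*)=1$, then row $i$ has coefficient zero at $s^*$. So $s^*$ remains a solution when this row is changed, and uniqueness gives the second claim.

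For the third claim, let $F'$ be the map defined by $p'$. Then
\[
\|s^*-s'\|_\infty\le\|F(s^*)-F(s')\|_\infty+\|F(s')-F'(s')\|_\infty\le\tfrac12\|s^*-s'\|_\infty+k.\qedhere
\]
\end{proof}

\subsection{A Random Discount Rule}

We want a rule that discounts few ballots, yet fully discounts some agent with a high score. We perturb the scores and discount each of the top $k$ agents in proportion to its lead over the $(k+1)$st. This works unless those $k+1$ agents are nearly tied. A larger $k$ makes a near tie less likely but requires more noise, so we run several values of $k$ together.

Let $K$ be the smallest of $1,2,4,\dots$ with $K\ge\ln n$. Then $K<2\ln n<n$. We call the elements of $\mathcal K=\{1,2,4,\dots,K\}$ \emph{levels}.

\begin{algorithm}[ht]
For each $k\in\mathcal K$ and $i\in[n]$, independently draw an exponential variable $E^k_i$ with mean $64k^2$. Set $Z^k_i=\lfloor E^k_i\rfloor$.

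For $s\in\R^n$, let $\tau_k(s)$ be the $(k+1)$st largest entry of $s+Z^k$, and define
\[
p^k_i(s)=\min\Big\{1,\ \max\Big\{0,\ \frac{s_i+Z^k_i-\tau_k(s)}{16k^2}\Big\}\Big\}.
\]

Define $p_1(s)=1$, and $p_i(s)=\max_{k\in\mathcal K}p^k_i(s)$ for $i\ne1$.

Find the solution $s^*$ of \eqref{eq:fixed}.

Among the agents with $p_i(s^*)=1$, select the one with the largest $s^*_i$, breaking ties by index.

\caption{Impartial selection by discounted scores}
\label{mech}
\end{algorithm}

\begin{lemma}\label{lem:impartial}
For every outcome of line 1, the map $p$ is a discount rule, and $\|p(s)\|_1\le2K$ for all $s$. Mechanism \ref{mech} always selects an agent and is universally impartial.
\end{lemma}

\begin{proof}
An order statistic is $1$-Lipschitz in the maximum norm, so each $p^k_i$ is $1/(8k^2)$-Lipschitz. The vector $p^k(s)$ has at most $k$ nonzero entries, so $p^k(s)$ and $p^k(s')$ differ in at most $2k$ entries. Therefore
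\[
\|p(s)-p(s')\|_1\le\sum_{k\in\mathcal K}\frac{2k}{8k^2}\|s-s'\|_\infty\le\frac12\|s-s'\|_\infty.
\]
Also $\|p(s)\|_1\le1+\sum_{k\in\mathcal K}k=2K$.

Agent $1$ is always eligible in line 5, so there is a winner. Once the noise is fixed, the winner is a function of $s^*$. By Lemma \ref{lem:fixed}, an agent who wins with one ballot obtains the same $s^*$, and hence wins, with every ballot. So whether an agent wins does not depend on its ballot.
\end{proof}

To bound the loss we use the following property of exponential noise, in a form close to that of \cite{MPVX15}.

\begin{lemma}\label{lem:spacing}
Fix $a\in\R^n$, $1\le k<n$ and $t>0$. Let $X_i=a_i+E_i$, where the $E_i$ are independent exponential variables with mean $b$. The probability that the largest and the $(k+1)$st largest of the $X_i$ differ by at most $t$ is at most $(t/b)^k$.
\end{lemma}

\begin{proof}
Condition on the set $I$ of the top $k$ indices and on the values $X_j$ for $j\notin I$. Let $\tau$ be the largest of these values. The variables $X_i$ with $i\in I$ are then independent, each conditioned to exceed $\tau$. By memorylessness, $X_i-\max\{a_i,\tau\}$ is exponential with mean $b$. Each of them therefore satisfies $X_i\le\tau+t$ with probability at most $1-e^{-t/b}\le t/b$.
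\end{proof}

Say that level $k$ \emph{succeeds} if $\max_i(s^*_i+Z^k_i)-\tau_k(s^*)\ge16k^2$, and that it \emph{fails} otherwise. Lemma \ref{lem:spacing} does not apply directly, because $s^*$ depends on the noise. We handle this by comparing $s^*$ with the solution in which level $k$ is left out.

\begin{lemma}\label{lem:fail}
Fix a profile and a level $k$. Conditioned on any values of the noise at the other levels, level $k$ fails with probability at most $e^{-k}$.
\end{lemma}

\begin{proof}
Define $p'$ as in line 3, with $p^k$ replaced by zero. The proof of Lemma \ref{lem:impartial} shows that $p'$ is a discount rule. Its solution $s'$ is fixed by the conditioning. Since $\|p(s)-p'(s)\|_1\le k$, Lemma \ref{lem:fixed} gives $\|s^*-s'\|_\infty\le2k$.

Every entry of $(s^*+Z^k)-(s'+E^k)$ thus lies in $[-2k-1,2k]$. If level $k$ fails, the largest and the $(k+1)$st largest entries of $s'+E^k$ differ by at most $16k^2+4k+1\le21k^2$. By Lemma \ref{lem:spacing}, this has probability at most $(21/64)^k\le e^{-k}$.
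\end{proof}

\begin{theorem}\label{thm:upper}
Mechanism \ref{mech} is universally impartial, always selects an agent, and has loss at most $390(1+\ln n)$ in the weighted model.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:impartial}, it remains to bound the loss. The same lemma and \eqref{eq:fixed} give
\[
d_j-2K\le s^*_j\le d_j\qquad\text{for all }j.
\]
Let $w$ be the winner, and let $Y_k=\max_iE^k_i$. Suppose level $k$ succeeds, and let $i$ maximize $s^*_i+Z^k_i$. Then $p_i(s^*)=1$, so
\[
d_w\ge s^*_w\ge s^*_i\ge\max_js^*_j-Y_k\ge\Delta-2K-Y_k.
\]
Applying this to the smallest successful level, if there is one, we obtain
\[
\Delta-d_w\le2K+Y_1+\sum_{k\in\mathcal K,\,k>1}Y_k\,\one[\text{level }k/2\text{ fails}]+n\,\one[\text{level }K\text{ fails}].
\]
We have $\E[Y_k]=64k^2\sum_{j=1}^n1/j\le64k^2(1+\ln n)$. The variable $Y_k$ depends only on the noise at level $k$, so Lemma \ref{lem:fail} applies to level $k/2$ conditionally on $Y_k$. Hence
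\[
\E[\Delta-d_w]\le4\ln n+64(1+\ln n)\Big(1+\sum_{k=2,4,8,\dots}k^2e^{-k/2}\Big)+ne^{-K}.
\]
The sum over $k$ is less than $5$, and $ne^{-K}\le1$. This proves the bound.
\end{proof}

\begin{remark}
For a rational profile, the winner can be computed exactly in polynomial time from the integers $Z^k_i$. The map $F$ of Lemma \ref{lem:fixed} is piecewise affine, with rational coefficients of polynomial length. On each full-dimensional piece its linear part has norm at most $1/2$. So $s^*$ solves a nonsingular rational linear system and has polynomial length. Each iteration of $F$ halves the distance to $s^*$, and after polynomially many iterations continued fractions recover $s^*$ exactly.
\end{remark}

\appendix

\section{Omitted Proofs}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:gadget}]
The squared Euclidean norm takes at most $D4^D$ values on $\{1,\dots,2^D\}^D$. Let $h$ be its most frequent value, and let $V$ be the set of points where it equals $h$. Then
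\begin{equation}\label{eq:sphere}
h\le D4^D,\qquad\frac{2^{D^2-2D}}D\le|V|\le2^{D^2},\qquad|V+V|\le2^{D^2+D}.
\end{equation}
For $v,\lambda\in V$ put
\[
g(v,\lambda)=h-\langle v,\lambda\rangle=\tfrac12\|v-\lambda\|_2^2.
\]
This is an integer between $0$ and $h$, and it is zero exactly when $v=\lambda$. Set
\[
Q=20|V|,\qquad\sigma=\sqrt{2|V|\ln|V|},\qquad m_0=\lceil\sigma\ln(4h|V|)\rceil,\qquad B=2m_0h^2.
\]
Let $W$ be the disjoint union of \emph{pools} $W_\lambda$, one for each $\lambda\in V$, each of size $2Q^B$. Let $L=2m_0h+1$. For large $D$ we have $L\le|W|$ and
\[
\log_2|W|\le2^{D^2/2+4D}D^{O(1)}\le2^{D^2/2+5D}.
\]

\medskip\noindent\emph{The distributions.}
A \emph{filter of strength $t$} on a pool is a random vector in $\{0,-1\}^W$ that vanishes outside the pool. Inside the pool, each entry is independently $0$ with probability $Q^{-t}$ and $-1$ otherwise. A filter of strength $0$ is the zero vector. All filters below are independent given their strengths.

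All members of $W_v$ have the same veto distribution, which we denote by $\pi_v$. To sample from it, start with the all-ones vector and add, on each pool $W_\lambda$, a filter of strength $g(v,\lambda)$. The result lies in $\{0,1\}^W$.

Let $P$ be the product distribution on integer arrays $m=(m_{\lambda,t})_{\lambda\in V,\,t\in[h]}$ in which each entry equals $j\in\mathbb Z$ with probability proportional to $e^{-|j-m_0|/\sigma}$. An entry lies outside $[0,2m_0]$ with probability at most $2e^{-m_0/\sigma}\le1/(2h|V|)$. Let $P'$ be $P$ conditioned on all entries lying in $[0,2m_0]$. By a union bound, $P'\le2P$ pointwise.

To sample from $\kappa$, draw $m\sim P'$ and sum the following filters over all pools $W_\lambda$:
\begin{enumerate}
\item $m_{\lambda,t}$ filters of strength $t$, for each $t\in[h]$;
\item one balancing filter of strength $B-\sum_tt\,m_{\lambda,t}$, which is nonnegative by the choice of $B$.
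\end{enumerate}
Each pool receives at most $L$ filters, of total strength $B$. Finally, let
\[
\mu=\frac1{|V|}\sum_{v\in V}\kappa*\pi_v.
\]
Both $\kappa$ and $\mu$ are supported on integer vectors in $[-L,L]^W$, so we have an integral gadget.

\medskip\noindent\emph{The first veto is visible.}
Draw $v$ uniformly from $V$, and draw $x\sim\kappa*\pi_v$. All entries of $x$ are at most $1$. Given $v$ and $m$, the entries in $W_\lambda$ equal $1$ independently with probability $Q^{-B-g(v,\lambda)}$. So $W_v$ contains an entry equal to $1$ with probability at least $1-e^{-2}$, while the expected number of such entries in the other pools is at most $2|V|/Q=1/10$. With probability at least $3/4$, all maximizers of $x$ therefore lie in $W_v$.

Let $\ell(x)$ be the index of the pool containing all maximizers of $x$, with $\ell(x)=\bot$ if there is no such pool. We have shown that $\Pr[v\ne\ell(x)]\le1/4$. By Markov's inequality, with probability at least $1/2$ over $x\sim\mu$, we have $\Pr[v=\ell(x)\mid x]\ge1/2$. For such $x$, Bayes' rule gives
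\begin{equation}\label{eq:visible}
(\kappa*\pi_{\ell(x)})(x)\ge\frac{|V|}2\,\mu(x).
\end{equation}
Since $x$ is an integer vector, the elements with $x(w)>\max x-1$ are exactly its maximizers. By \eqref{eq:visible}, the gadget has margin $1$ and ratio $|V|/(2\Lambda)$.

\medskip\noindent\emph{The second veto is hidden.}
We now bound $\Lambda$. Let $I(v)$ be the array with entries $I(v)_{\lambda,t}=\one[g(v,\lambda)=t]$. Fix $v'\in V$, and generate $y\sim\mu*\pi_{v'}$ using a uniform $v\in V$ and $m\sim P'$. Put
\[
m'=m+I(v)+I(v'),\qquad\zeta=v+v'.
\]
Then $y$ is twice the all-ones vector plus a sum of filters. On $W_\lambda$, these consist of $m'_{\lambda,t}$ filters of strength $t$ for each $t\in[h]$, and one more filter of strength
\[
B-\sum_tt\,m_{\lambda,t}=B-\sum_tt\,m'_{\lambda,t}+2h-\langle\zeta,\lambda\rangle.
\]
The conditional law of $y$ given $(m,v,v')$ thus depends only on $(m',\zeta)$. Moving the maximum over $v'$ inside the sum over $(m',\zeta)$, and then summing over $y$, we get
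\begin{equation}\label{eq:leak}
\Lambda\le\sum_{m',\zeta}\max_{v'}\Pr[m',\zeta\mid v']
\le\frac2{|V|}\sum_{\zeta\in V+V}\ \sum_{m'}\ \max_{J\in\mathcal J_\zeta}P(m'-J).
\end{equation}
Here $\mathcal J_\zeta=\{I(v)+I(v'):v,v'\in V,\ v+v'=\zeta\}$. This set has at most $|V|$ elements. For each of them the entries belonging to one pool sum to at most $2$, so $\|J\|_2^2\le4|V|$.

For $m'\sim P$, let $\xi_J=\ln\big(P(m'-J)/P(m')\big)$. This is a sum of independent terms, one for each $(\lambda,t)$. Each term has absolute value at most $J_{\lambda,t}/\sigma$, and has nonpositive mean by Jensen's inequality. With $q=\ln|V|\ge1$, Hoeffding's lemma gives
\[
\E[e^{q\xi_J}]\le\exp\Big(\frac{q^2\|J\|_2^2}{2\sigma^2}\Big)\le e^q.
\]
It follows that
\[
\sum_{m'}\max_{J\in\mathcal J_\zeta}P(m'-J)
=\E\Big[\max_{J\in\mathcal J_\zeta}e^{\xi_J}\Big]
\le\Big(\sum_{J\in\mathcal J_\zeta}\E[e^{q\xi_J}]\Big)^{1/q}
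\le(|V|e^q)^{1/q}=e^2.
\]
By \eqref{eq:leak}, $\Lambda\le15|V+V|/|V|$. Using \eqref{eq:sphere}, the ratio of the gadget is at least
\[
\frac{|V|}{2\Lambda}\ge\frac{|V|^2}{30|V+V|}\ge\frac{2^{D^2-5D}}{30D^2}\ge4\cdot2^{D^2-6D}
\]
for all sufficiently large $D$.
\end{proof}

\end{document}
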